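# Planar maps with matter and operator continued fractions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the continued fraction approach to distances in planar maps to cubic maps coupled to ferromagnetic matter. This includes Ising and Potts spins at any temperature and field, and embeddings in $\mathbb Z^D$. Cutting the map along geodesics produces a continued fraction whose coefficients are positive operators. Without solving the matter model, we deduce that pure gravity is extremal in two respects. First, the partition functions always satisfy $\sum_n n^{3/2}Z_nt_c^n=\infty$, so the string exponent is at least $-1/2$. Second, for finitely many spin values, a random map of size $n$ lies within distance $O(n^{1/4}\log n)$ of a tree. Any scaling limit other than a real tree therefore has distance exponent at most $1/4$. Both exponents are attained in the absence of matter.

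## 1. Introduction

### 1.1. General introduction

A random planar map carrying a statistical model is the discrete version of two-dimensional gravity coupled to matter [2]. Two exponents summarize its large scale behaviour. The *string exponent* $\gamma$ governs the partition function of rooted maps of size $n$, through $Z_n\approx t_c^{-n}n^{\gamma-2}$. The *dimension* $d$ governs distances, which are of order $n^{1/d}$. Without matter, $\gamma=-1/2$ and $d=4$.

The KPZ formula [3] predicts that $\gamma$ increases with the central charge, which is non-negative for unitary matter. One thus expects pure gravity to be extremal: $\gamma\ge-1/2$, and $d\geq 4$ unless the surface degenerates into a tree.

So far these inequalities have been checked one model at a time. The value of $\gamma$ follows from exact solutions for the Ising model [4] and for some Potts models [5]. The dimension of Liouville quantum gravity increases with the central charge [6]. Critical Fortuin–Kasteleyn maps were recently shown to converge to Liouville spheres for $q<4$ and to a tree for $q>4$ [7].

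For unsolved models, the classical estimate is the mean-field bound $\gamma\le1/2$ [2,8], which goes in the opposite direction. We know of no general lower bound, not even one excluding stretched exponential corrections to $t_c^{-n}$. Positivity of the weights cannot suffice, since spanning trees give $\gamma=-1$ [9] and bipolar orientations give $\gamma=-2$ [10].

Our starting point is the work of Bouttier and Guitter [1]. Without matter, they encode distances in a continued fraction whose coefficients count *slices*, that is, pieces of map bounded by two geodesics. With matter, neighbouring slices interact through the spins along their common boundary, and the exact solution is lost. The aim of this paper is to show that the structure nevertheless survives, with slices becoming positive operators, and that this is enough to prove both inequalities.

Several ingredients have known ancestors. Cubic maps with exponential edge lengths were studied without matter by Ambjørn and Budd [11], and the contour coding goes back to Mullin [9]. The operator built in Sect. 2 is an operator-valued semicircular element [12], and our continued fraction is its Dyson equation [13]. The overall strategy combines reflection positivity [14] with mean-field bounds in the spirit of [15]. The main new step is an inequality obtained by moving the origin of distances, which bounds operator norms by partition functions.

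The results are stated in Sect. 1.2. Sect. 2 builds the continued fraction and Sect. 3 explains how to move the origin. Sects. 4 and 5 establish the two bounds. Sect. 6 treats examples and Sect. 7 discusses what remains open.

### 1.2. Overview of the main results

The matter is specified by a finite or countable set $S$ of spins, weights $0<w_x\le1$, and a symmetric matrix $H$ such that
$$H_{xx'}\le0\quad(x\ne x'),\qquad \sum_{x'}H_{xx'}\ge1. \tag{1.1}$$
We assume that $(H,w)$ is invariant under a group of permutations of $S$ with finitely many orbits, and we let $S_0$ be a set of representatives. For finite $S$, the trivial group will do. Put $C=H^{-1}$.

A *map of size $n$* is a planar map with one univalent vertex, the root, and $2n-1$ trivalent vertices. It has $n$ independent cycles and is dual to a triangulation. We set
$$Z_n=\sum_{\text{maps of size }n}\ \sum_{\sigma:\ \sigma_{\rm root}\in S_0}\ \prod_{\text{vertices }v}w_{\sigma_v}\prod_{\text{edges }uv}C_{\sigma_u\sigma_v},\qquad \zeta_p(t)=\sum_{n\ge1}n^pZ_nt^n. \tag{1.2}$$
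Let $t_c$ be the radius of convergence of $\zeta_0$.

This is the planar expansion of the multi-matrix model with action $\frac12\sum H_{xx'}\mathrm{tr}X_xX_{x'}-\frac g3\sum w_x\mathrm{tr}X_x^3$. For finite $S$, every positive definite $H$ with non-positive off-diagonal entries is brought to the form (1.1) by rescaling the $X_x$. Thus all ferromagnetic cubic models are included.

The symbols $\lesssim$ and $\gtrsim$ hide constants depending only on $(H,w)$, and $\preceq$ is the order on self-adjoint operators. We prove three statements.

**(A) Continued fraction.** *There are an explicit Hilbert space, a completely positive map $\mathcal S$ on its operators and a positive functional $\langle\cdot\rangle$ such that, for $0\le t<t_c$,*
$$\zeta_0(t)=\langle M-1\rangle,\qquad M=\bigl(1-t\,\mathcal S[M]\bigr)^{-1}. \tag{1.3}$$
*Moreover $(Z_{n+1})_{n\ge0}$ is the moment sequence of a positive measure on $[0,1/t_c]$.*

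**(B) String exponent.** *For every model as above,*
$$\sum_{n\ge1}n^{3/2}Z_n\,t_c^{\,n}=\infty. \tag{1.4}$$
*In particular, if $Z_n=t_c^{-n}n^{\gamma-2+o(1)}$ then $\gamma\ge-1/2$. More precisely, for $t_c/2\le t<t_c$,*
$$\zeta_1(t)^{21}\,\zeta_{3/2}(t)\,\zeta_2(t)\gtrsim(t_c-t)^{-1/2}, \tag{1.5}$$
*and the first factor may be omitted when $S$ is finite. Finally, $n^{-300}\le Z_nt_c^n\lesssim1$ for all large $n$.*

Without matter the series (1.4) diverges only logarithmically, so its exponent is optimal. The exponents $21$ and $300$ are not.

For the last statement, write $C=\int_0^\infty e^{-sH}ds$ and regard $s$ as the length of an edge. This turns (1.2) into a probability measure on maps of size $n$ with edge lengths.

**(C) Distances.** *Let $S$ be finite. There is a constant $A$ such that, with probability $1-O(1/n)$, the distance $d$ in the map and the distance $d_T$ in its tree of geodesics from the root satisfy*
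$$d\le d_T\le d+A\,n^{1/4}\log n. \tag{1.6}$$
*Consequently, if $a_n/(n^{1/4}\log n)\to\infty$, every subsequential Gromov–Hausdorff limit of the maps rescaled by $a_n^{-1}$ is a real tree. This holds both for $d$ and for the graph distance.*

## 2. From maps with matter to continued fractions, via geodesic trees

In this section we establish (1.3). We cut the map into a tree (Sect. 2.1), translate its contour into a product of operators (Sect. 2.2) and sum over the gluings (Sect. 2.3). Sect. 2.4 collects the formulas needed for marked maps.

### 2.1. Cutting along geodesics

By (1.1), $p_s=e^{-s(H-1)}$ is a symmetric sub-Markov semigroup with bounded rates. This is where ferromagnetism enters. Let $P_x^s$ be the sub-probability measure on its trajectories of duration $s$ started from $x$. Since $C=\int_0^\infty e^{-s}p_s\,ds$, we may give each edge a length and a spin trajectory. By symmetry, the trajectory may be read in either direction.

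Call *height* the distance to the root. For almost all lengths, every vertex has a unique geodesic to the root, and these geodesics form a spanning tree. Each of the $n$ remaining edges contains exactly one point with two geodesics, its *cut point*.

Cutting at these points gives a plane binary tree $T$ with $2n$ leaves. The leaves are paired without crossings, and paired leaves have the same height and the same spin. Conversely, gluing the paired leaves of any such tree gives a planar map whose distance to the root is the height in $T$.

If an edge $uv$ has its cut point at height $y$, its length is $2y-h_u-h_v$, where $h_u,h_v$ are the heights of its ends. Passing from lengths to heights thus produces a factor $2$ per cut point. The resulting weight of $T$ is the product of:

1. $e^{-\text{total length}}$;
2. the law of the spin chain run upwards along $T$, independently on the two branches above each branch point;
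3. a factor $w$ at the root and at each branch point, with Lebesgue measure on the height of the latter;
4. a factor $2\,dy$ for each pair of leaves at height $y$, whose spins must agree.

The contour of $T$ alternately visits leaves and branch points. We call the latter *valleys*. The successive heights $y_1,z_1,y_2,\dots,y_m$, subject to $0<z_i<\min(y_i,y_{i+1})$, determine the tree.

### 2.2. Operators on spin trajectories

The state of the contour is the spin trajectory along the geodesic from the root to the current point. We therefore introduce the real Hilbert spaces
$$\mathcal H_y=\bigoplus_{x\in S_0}L^2(P_x^y),\qquad \mathfrak H=\int_{z\ge0}^\oplus\mathcal H_z\,dz .$$
Climbing from a valley to a leaf at height $y$ is described by $\alpha_y^*:\mathfrak H\to\mathcal H_y$, where
$$(\alpha_y^*\psi)(\omega)=\int_0^y e^{-(y-z)/2}\sqrt{w_{\omega(z)}}\ \psi(\omega|_{[0,z]})\,dz. \tag{2.1}$$
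Its adjoint $\alpha_y$ describes the descent. The component $\mathcal H_y\to\mathcal H_z$ of $\alpha_y$ has norm at most $e^{-(y-z)/2}1_{z\le y}$, so $\|\alpha_y\|\le1$.

A *leaf operator* is an operator $\int\alpha_yX_y\alpha_y^*\,dy$ with $\sup_y\|X_y\|<\infty$. The simplest one is
$$L=\int_0^\infty\alpha_y\alpha_y^*\,dy,$$
and $\|L\|\le4$ by Young's inequality.

The root is described as follows. For $x\in S_0$, let $\Omega_x^\varepsilon\in\mathfrak H$ equal $1/\varepsilon$ on the constant trajectories $x$ of duration less than $\varepsilon$, and $0$ elsewhere. As $\varepsilon\to0$, $\alpha_y^*\Omega_x^\varepsilon$ converges, with domination by $2e^{-y/2}$, to
$$\alpha_y^*\Omega_x:=e^{-y/2}\sqrt{w_x}\,1_{\omega(0)=x}.$$
We set
$$\langle X\rangle=\lim_{\varepsilon\to0}\sum_{x\in S_0}(\Omega_x^\varepsilon,X\Omega_x^\varepsilon).$$
The symbol $\Omega_x$ is not itself a vector of $\mathfrak H$. However, it will always stand next to some $\alpha_y^*$ once the outermost resolvents are expanded, so the limits below exist. As a limit of positive functionals, $\langle\cdot\rangle$ respects operator inequalities and satisfies the Cauchy–Schwarz inequality.

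Let $1_x$ be the projection on trajectories ending with spin $x$, and put $\beta_{y,x}=\alpha_y1_x\alpha_y^*$. Then
$$\langle\beta_{y_1,x_1}\cdots\beta_{y_m,x_m}\rangle$$
is the total weight 1–3 of the trees whose leaves have the given heights and spins. Indeed, each scalar product in $\mathfrak H$ integrates over one valley and supplies its factor $w$. The portion of trajectory between that valley and the next leaf is integrated against the chain. Each segment of the tree is climbed once and descended once, which gives $e^{-\text{total length}}$.

### 2.3. The continued fraction

Write $\mathcal D(X)=\sum_x1_xX1_x$. A pair of leaves enclosing an operator $X$ contributes
$$\mathcal S[X]=2\int_0^\infty dy\sum_{x\in S}\beta_{y,x}X\beta_{y,x}=2\int_0^\infty\alpha_y\,\mathcal D(\alpha_y^*X\alpha_y)\,\alpha_y^*\,dy. \tag{2.2}$$
This map is completely positive. For $X\succeq0$ it satisfies
$$0\preceq\mathcal S[X]\preceq2\sup_y\|\alpha_y^*X\alpha_y\|\;L. \tag{2.3}$$

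The open pairs are stored in the Fock space $\mathcal F=\bigoplus_{\ell\ge0}L^2(\mathbb R_+\times S)^{\otimes\ell}$. We call $\ell$ the *level* and denote by $Q_\ell$ the corresponding projection of $\mathfrak H\otimes\mathcal F$. Let $a^*$ raise the level by sending $\psi\otimes f$ to the function $(y,x)\mapsto\sqrt2\,\beta_{y,x}\psi\otimes f$.

Operators on $\mathfrak H$ act on the first factor, and then $aXa^*=\mathcal S[X]$. In particular $a$ is bounded. Put
$$J=a+a^*,\qquad t_*=\|J\|^{-2}.$$
Let $E[\cdot]$ denote compression to level $0$. We write $\langle X\rangle$ for $\langle E[X]\rangle$.

Expanding $E[J^{2n}]$ gives a sum over Dyck paths, that is, over non-crossing pairings. By Sects. 2.1 and 2.2,
$$Z_n=\langle J^{2n}\rangle,\qquad\text{so that}\qquad Z_{n+1}=\int\lambda^{2n}\,d\varrho(\lambda). \tag{2.4}$$
Here $\varrho$ is the sum of the spectral measures of $J$ at the vectors $\xi_x=a^*\Omega_x$, which lie in level $1$. Since $J$ changes the parity of the level, both $\varrho$ and the spectrum of $J$ are symmetric.

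It follows that $t_*\le t_c$ and that $Z_nt_*^n$ is non-increasing. We shall prove in Sect. 4.4 that $t_*=t_c$.

For $t<t_*$, define
$$G=(1-\sqrt t\,J)^{-1},\qquad M=E[G],\qquad \Sigma=t\,\mathcal S[M],\qquad \mu=1-t/t_*.$$
Splitting a Dyck path at its returns to level $0$ gives $M=(1-\Sigma)^{-1}$, which is (1.3). Since $G$ is positive and invertible, we have $0\preceq\Sigma\prec1$ and $M\succeq1$. All these operators also have non-negative kernels.

From now on $t_*/2\le t<t_*$. In particular $\zeta_p(t)\gtrsim1$.

### 2.4. Marked maps

Put $\mathcal K[X]=t\,M\mathcal S[X]M$. Splitting at the last passage at each level gives $Q_\ell GQ_0=(\sqrt t\,Ma^*)^\ell MQ_0$. Hence
$$E[GXQ_\ell G]=\mathcal K^\ell[MXM],\qquad E[GXG]=\sum_{\ell\ge0}\mathcal K^\ell[MXM]=M\widetilde XM, \tag{2.5}$$
where
$$\widetilde X=X+t\,\mathcal S\bigl[E[GXG]\bigr].$$
The map $X\mapsto\widetilde X$ is linear and preserves $\preceq$.

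With two insertions $X$ and $X'$, let $\ell$ be the number of pairs surrounding both. Inside the innermost such pair, the pairs surrounding only $X$ and those surrounding only $X'$ form two separate nests. Therefore
$$E[GXGX'G]=\sum_{\ell\ge0}\mathcal K^\ell\bigl[M\widetilde XM\widetilde X'M\bigr]. \tag{2.6}$$

An insertion of $L$ is an unpaired leaf, that is, an extra univalent vertex. Attaching a loop to such a vertex raises the size by one and multiplies the weight by $w_xC_{xx}\gtrsim1$. A map of size $n$ has at most $n$ loops, so
$$\langle GLG\rangle\lesssim\zeta_1,\qquad\langle GLGLG\rangle\lesssim\zeta_2. \tag{2.7}$$

## 3. Slices and the change of origin

The operator $U_y=\alpha_y^*M\alpha_y$ enumerates slices whose top is at height $y$, and it plays the role of the coefficient $R_n$ of [1]. Its two arguments are the spin trajectories on the two geodesic sides. The purpose of this section is to express its matrix elements in terms of closed maps, by moving the origin to the point where the two sides merge.

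Fix a unit vector $\phi\ge0$ in $\mathcal H_y$. For $0<r<y$, split a trajectory into an initial part $\eta$ of duration $y-r$ and a final part of duration $r$. Let $\phi_\eta$ be $\phi$ viewed as a function of the final part. After applying a symmetry that sends the last spin of $\eta$ into $S_0$, it is a vector of $\mathcal H_r$. Define
$$\rho_r=\int\phi_\eta\phi_\eta^*\,P(d\eta),\qquad \rho=\int_0^y\alpha_r\rho_r\alpha_r^*\,dr,$$
where $P=\sum_{x\in S_0}P_x^{y-r}$. By the Markov property, $\rho_r$ is a positive operator of trace $\|\phi\|^2=1$. Its norm is thus at most $1$, which gives
$$0\preceq\rho\preceq L. \tag{3.1}$$

Let $W$ be a product of leaves with prescribed heights and spins. The number $(\alpha_y\phi,W\alpha_y\phi)$ is an integral over valleys, including one at each end of $W$. Almost surely exactly one of them is lowest. Suppose that it lies at height $y-r$ and splits $W$ as $W_1W_2$. We call $r$ the *depth*.

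All trajectories involved share their initial part $\eta$, and the weight above height $y-r$ depends on $\eta$ only through $\phi_\eta$ and the last spin of $\eta$. We may therefore take this valley as a new root. With $\Pi=\sum_{x\in S_0}\Omega_x\Omega_x^*$, the contribution of this case is $dr$ times
$$\mathrm{Tr}\bigl(\rho_r\,\alpha_r^*W_1\Pi W_2\,\alpha_r\bigr)=\bigl\langle W_2\,\alpha_r\rho_r\alpha_r^*\,W_1\bigr\rangle. \tag{3.2}$$
Here the heights in $W_1,W_2$ are measured from the new root, and the spins are transported by the chosen symmetry.

We now sum over heights, spins and pairings. All terms are non-negative, and the measures of summation are invariant under the shift and the symmetry. The left side of (3.2) gives
$$(\phi,U_y\phi)=\int_0^y\mathrm{Tr}(\rho_rY_r)\,dr,\qquad Y_r=\alpha_r^*E[G\Pi G]\alpha_r. \tag{3.3}$$
The trace $\mathrm{Tr}\,Y_r=\langle G\alpha_r\alpha_r^*G\rangle$ counts maps with a second univalent vertex at distance $r$ from the root. It is the distance-dependent two-point function in the presence of matter.

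On the right side of (3.2) the leaves have been cyclically rotated, and a non-crossing pairing remains non-crossing under rotation. Applying this to $E[G]$, and then to $E[GLG]$, where the lowest valley comes either before or after $L$, we obtain
$$(\phi,U_y\phi)=\langle G\rho G\rangle, \tag{3.4}$$
$$\bigl(\phi,\alpha_y^*E[GLG]\alpha_y\,\phi\bigr)=\langle GLG\rho G\rangle+\langle G\rho GLG\rangle. \tag{3.5}$$

The norm of a self-adjoint operator with non-negative kernel is the supremum of its quadratic form over unit vectors $\phi\ge0$. Hence (3.1), (3.4) and (2.7) yield
$$u:=\sup_y\|U_y\|\le\langle GLG\rangle\lesssim\zeta_1. \tag{3.6}$$
Finally, the height is one-dimensional, and this lets us control $M$ by its diagonal blocks $U_y$. We show in Appendix A that
$$\|M\|\lesssim(1+u)^7. \tag{3.7}$$

## 4. A lower bound on the string exponent

We now prove (B) by estimating in two ways the norm of
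$$B=\widetilde L=L+t\,\mathcal S[MBM]. \tag{4.1}$$
It must be large near $t_*$ (Sect. 4.1), and it is controlled by closed maps (Sects. 4.2 and 4.3). The two estimates are compared in Sect. 4.4.

### 4.1. The approach to the critical point

We first recall the easy half of Lehner's formula [16]. Suppose that $F=1-\Sigma'$ is positive and invertible, and that $t'\mathcal S[F^{-1}]\preceq\Sigma'$. With $V=F^{1/2}-\sqrt{t'}F^{-1/2}a^*$, we have
$$0\preceq V^*V=F-\sqrt{t'}J+t'\mathcal S[F^{-1}]\preceq1-\sqrt{t'}J.$$
Since the spectrum of $J$ is symmetric, this forces $t'\le t_*$.

Take $\Sigma'=\Sigma+\varepsilon B$ with $\varepsilon\|M\|\|B\|\le1/2$. The Neumann series gives $\|F^{-1}\|\le2\|M\|$ and
$$F^{-1}\preceq M+\varepsilon MBM+2\varepsilon^2\|M\|^3\|B\|^2.$$
For $t'>t$, (2.3) and (4.1) then imply
$$t'\mathcal S[F^{-1}]\preceq\Sigma+\varepsilon(B-L)+\bigl(4t\varepsilon^2\|M\|^3\|B\|^2+4(t'-t)\|M\|\bigr)L.$$
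Choose $\varepsilon=\delta\|M\|^{-3}\|B\|^{-2}$ with $\delta$ a small constant. This is allowed since $\|M\|\ge1$ and $\|B\|\ge\|L\|>0$. Choose also $t'-t=\varepsilon/(8\|M\|)$. The last bracket is then at most $\varepsilon$, so the right side is $\preceq\Sigma'$. Therefore $t'\le t_*$, that is,
$$\|M\|^2\|B\|\gtrsim\mu^{-1/2}. \tag{4.2}$$

### 4.2. From the norm to closed maps

Consider the positive functional
$$\Lambda(X)=\sum_{\ell\ge0}\langle\mathcal K^\ell[X]\rangle.$$
Let $\rho$ be as in Sect. 3. By (2.6), the two terms on the right of (3.5) are both equal to $\Lambda(MBM\widetilde\rho M)$. The Cauchy–Schwarz inequality gives
$$\Lambda(MBM\widetilde\rho M)^2\le\Lambda(MBMBM)\;\Lambda(M\widetilde\rho M\widetilde\rho M).$$

By (2.6) and (2.7), the first factor is $\langle GLGLG\rangle\lesssim\zeta_2$. For the second, (3.1) gives $0\preceq\widetilde\rho\preceq B$, hence
$$\widetilde\rho M\widetilde\rho\preceq\|M\|\,\|\widetilde\rho\|\,\widetilde\rho\preceq\|M\|\,\|B\|\,B.$$
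The second factor is thus at most $\|M\|\|B\|\,b$, where by (2.5)
$$b=\Lambda(MBM)=\sum_{\ell\ge0}(\ell+1)\langle GLQ_\ell G\rangle. \tag{4.3}$$

These bounds do not depend on $y$ or $\phi$. Inserting them in (3.5), and using (2.3) and (4.1), we get
$$\|B\|\lesssim1+\bigl(\zeta_2\,b\,\|M\|\,\|B\|\bigr)^{1/2}.$$
As $\|B\|$ is finite for $t<t_*$, this yields
$$\|B\|\lesssim1+\|M\|\,b\,\zeta_2. \tag{4.4}$$

### 4.3. The weight of the level

The quantity $b$ counts marked maps weighted by the level of the mark. We claim that
$$b\lesssim\zeta_{3/2}. \tag{4.5}$$
This says that the level is at most of the order of the square root of the size. We use polynomial approximation, as in [17].

The term $\ell=0$ of (4.3) is $\lesssim\zeta_1$. For $\ell\ge1$ we have $Q_\ell G\Omega_x=\sqrt t\,Q_\ell G\xi_x$, and $\|L\|\le4$. It therefore suffices to bound
$$\sum_{\ell\ge1}\ell\,\|Q_\ell G\xi_x\|^2=\sum_{k\ge1}\|Q_{\ge k}G\xi_x\|^2.$$

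Consider the Fejér polynomials
$$f_k(\cos\theta)=\left(\frac{\sin(k\theta/2)}{k\sin(\theta/2)}\right)^2.$$
The polynomial $f_k$ has degree $k-1$ and $f_k(1)=1$. So $(1-f_k(\lambda))/(1-\lambda)$ is a polynomial of degree at most $k-2$. Since $\xi_x$ lies in level $1$, such a polynomial in $J$ cannot bring it to level $k$. Hence
$$\|Q_{\ge k}G\xi_x\|\le\|f_k(\sqrt tJ)\,G\xi_x\|.$$

On $[-1,1)$ we have $0\le f_k(\lambda)\le\min\bigl(1,2k^{-2}(1-\lambda)^{-1}\bigr)$, so that $\sum_kf_k(\lambda)^2\lesssim(1-\lambda)^{-1/2}$. Therefore
$$\sum_{x\in S_0}\sum_{k\ge1}\|Q_{\ge k}G\xi_x\|^2\lesssim\int(1-\sqrt t\,\lambda)^{-5/2}\,d\varrho(\lambda).$$
Expanding the integrand and using (2.4) bounds this by a constant times $\zeta_{3/2}$, which proves (4.5).

### 4.4. Comparison of the two estimates

Combining (4.2), (4.4) and (4.5), and then (3.6) and (3.7), we arrive at
$$\mu^{-1/2}\lesssim\|M\|^3\,\zeta_{3/2}\,\zeta_2\lesssim\zeta_1^{21}\,\zeta_{3/2}\,\zeta_2. \tag{4.6}$$

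Suppose that $\zeta_{3/2}(t_*)<\infty$. Then $\zeta_1$ and $\zeta_{3/2}$ stay bounded as $t\to t_*$. Moreover,
$$\mu^{1/2}\zeta_2(t)=\sum_n(n\mu)^{1/2}(1-\mu)^n\;n^{3/2}Z_nt_*^n$$
tends to $0$ by dominated convergence. This contradicts (4.6).

Thus $\zeta_{3/2}(t_*)=\infty$, which implies $t_c\le t_*$ and hence $t_c=t_*$. This completes the proof of (A), (1.4) and (1.5). For finite $S$, we show in Sect. 5.1 that $\|M\|$ is bounded, which removes the factor $\zeta_1^{21}$.

For the pointwise bound, recall that $Z_nt_c^n$ is non-increasing. Suppose that $Z_Nt_c^N<N^{-300}$, and take $\mu=N^{-100}$. For $1\le p\le2$,
$$\zeta_p\lesssim N^{p+1}+N^{-300}\mu^{-p-1}\lesssim N^{p+1}.$$
Then (4.6) reads $N^{50}\lesssim N^{47.5}$, which fails for large $N$. This ends the proof of (B).

## 5. An upper bound on distances

Throughout this section $S$ is finite. We first show that $M$ stays bounded up to $t_c$ (Sect. 5.1). We then prove that slices of depth much larger than $\mu^{-1/4}$ are rare (Sect. 5.2) and deduce (C) (Sect. 5.3).

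### 5.1. A uniform bound on slices

Let $\phi\ge0$ be a unit vector of $\mathcal H_y$ supported on trajectories ending with a given spin $x$. For $z\ge y$, define $\phi^z\in\mathcal H_z$ by
$$\phi^z(\omega)=\phi(\omega|_{[0,y]})\,1[\omega\equiv x\text{ on }[y,z]].$$
Let $\psi\in\mathfrak H$ equal $\phi^z$ at the heights $z\in[y,y+1]$ and vanish elsewhere. Then $\|\psi\|\le1$.

The chain stays at $x$ for two units of time with probability bounded below. So, for $y'\in[y+1,y+2]$, we have the pointwise inequalities
$$1_x\alpha_{y'}^*\psi\gtrsim\phi^{y'},\qquad\alpha_{y'}\phi^{y'}\gtrsim\alpha_y\phi.$$
Since $M$ has a non-negative kernel, (2.2) gives
$$1\ge(\psi,\Sigma\psi)\gtrsim(\phi,U_y\phi).$$
A general vector is a sum of $|S|$ vectors with fixed final spin, so $u\lesssim1$. By (3.7), $\|M\|\lesssim1$ uniformly for $t<t_c$.

Put $M_{yy'}=\alpha_y^*M\alpha_{y'}$. As shown in Appendix A, there is then a constant $\kappa_0>0$ such that
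$$\|M_{yy'}\|\lesssim e^{-\kappa_0|y-y'|},\qquad\|\alpha_y^*M\Omega_x\|\lesssim e^{-\kappa_0y}. \tag{5.1}$$

### 5.2. Deep slices

Consider families $X=(X_y)_{y\ge0}$ of operators on $\mathcal H_y$ with $X_y=\mathcal D(X_y)$, equipped with the norm
$$\|X\|_2^2=\int\mathrm{Tr}\,X_y^*X_y\,dy.$$
On such families define
$$(\mathcal VX)_y=2t\int\mathcal D\bigl(M_{yy'}X_{y'}M_{y'y}\bigr)\,dy'.$$
This map is completely positive and symmetric with respect to the trace. By (2.5), the family $\bar Y_r=\mathcal D(Y_r)$ satisfies
$$\bar Y=\sum_{\ell\ge0}\mathcal V^\ell Y^0,\qquad Y^0_r=\mathcal D(\alpha_r^*M\Pi M\alpha_r). \tag{5.2}$$

We claim that, for the norm $\|\cdot\|_2$,
$$\|\mathcal V\|\le1-\sqrt\mu. \tag{5.3}$$
Indeed, $(\mathcal V^{\ell+1}1)_y=2t\,\mathcal D(\alpha_y^*\mathcal K^\ell[MLM]\alpha_y)$. By (2.5), its operator norm is at most $8t\|Q_\ell GQ_0\|^2$. Now use the expansion
$$\frac1{1-\sqrt{1-\mu}\,\cos\theta}=\frac1{\sqrt\mu}\Bigl(1+2\sum_{k\ge1}q^k\cos k\theta\Bigr),\qquad q^2=\frac{1-\sqrt\mu}{1+\sqrt\mu},$$
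with $\cos\theta$ replaced by $J/\|J\|$. Chebyshev polynomials of degree less than $\ell$ do not connect levels $0$ and $\ell$. Hence $\|Q_\ell GQ_0\|=O(q^\ell)$ at fixed $t$.

Any symmetric completely positive map $\Phi$ satisfies the Kadison–Schwarz inequality $\Phi(X)^*\Phi(X)\preceq\|\Phi(1)\|\,\Phi(X^*X)$. Taking traces gives $\|\Phi(X)\|_2\le\|\Phi(1)\|\,\|X\|_2$. Applied to $\Phi=\mathcal V^\ell$, this shows that $\mathcal V$ has spectral radius at most $q^2$. Since $\mathcal V$ is self-adjoint, (5.3) follows.

We next apply Davies' method [18]. Let $g(y)=\kappa\min(y,y_0)$ with $0<\kappa\le\kappa_0$, and put $X=e^g\bar Y$. By (5.2),
$$X=e^gY^0+e^g\mathcal Ve^{-g}X.$$
By (5.1), $\|e^gY^0\|_2\lesssim1$, and the block $\mathcal V_{yy'}$ has norm $\lesssim e^{-2\kappa_0|y-y'|}$. The symmetry of $\mathcal V$ cancels the term linear in $\kappa$:
$$(X,e^g\mathcal Ve^{-g}X)=\iint\cosh\bigl(g(y)-g(y')\bigr)\,(X_y,\mathcal V_{yy'}X_{y'})\,dy\,dy'\le\bigl(1-\sqrt\mu+O(\kappa^2)\bigr)\|X\|_2^2.$$
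Taking $\kappa=\delta\mu^{1/4}$ with $\delta$ a small constant gives $\|X\|_2\lesssim\mu^{-1/2}$. We let $y_0\to\infty$ and use the Cauchy–Schwarz inequality to obtain
$$\int_R^\infty(\mathrm{Tr}\,\bar Y_r^2)^{1/2}\,dr\lesssim\mu^{-1}e^{-\delta\mu^{1/4}R}. \tag{5.4}$$

### 5.3. Approximation by the geodesic tree

The two geodesics from a cut point merge at the lowest valley between its two leaves. Call *depth* of the cut point its distance to this valley. Let $U_y^R$ be the part of $U_y$ made of slices of depth at least $R$. It is obtained by restricting (3.3) to $r\ge R$.

If $\phi$ has a fixed final spin, then $\rho_r=\mathcal D(\rho_r)$. In that case
$$\mathrm{Tr}(\rho_rY_r)=\mathrm{Tr}(\rho_r\bar Y_r)\le(\mathrm{Tr}\,\bar Y_r^2)^{1/2}.$$
So (5.4) bounds $\sup_y\|\mathcal D(U_y^R)\|$.

The generating function of maps with a marked cut point of depth at least $R$ is $\langle G\Sigma^RG\rangle$, where
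$$\Sigma^R=2t\int\alpha_y\mathcal D(U^R_y)\alpha_y^*\,dy\preceq2t\sup_y\|\mathcal D(U_y^R)\|\;L.$$
By (2.7) and $\zeta_1\lesssim\mu^{-2}$, this generating function is $\lesssim\mu^{-3}e^{-\delta\mu^{1/4}R}$.

Take $\mu=1/n$. By (B), $Z_nt^n\gtrsim n^{-300}$. A random map of size $n$ therefore has a cut point of depth at least $R$ with probability $\lesssim n^{303}e^{-\delta Rn^{-1/4}}$. This is $O(1/n)$ when $R$ is a large multiple of $n^{1/4}\log n$.

Assume now that all depths are less than $R$. Let $v,v'$ be two points of $T$, and let $m$ be the point where their geodesics to the root merge. If $m$ is $v$ or $v'$, then $d(v,v')=d_T(v,v')$.

Otherwise, a shortest path from $v$ to $v'$ must leave the component of $T\setminus\{m\}$ containing $v$. It does so through $m$ or through a cut point. In the second case, the two geodesics from that cut point merge at $m$ or below it, so the cut point is within distance $R$ of $m$. In both cases
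$$d(v,v')\ge d(v,m)+d(m,v')-2R=d_T(v,v')-2R,$$
which proves (1.6). A Gromov–Hausdorff limit of trees is a real tree, so the statement on limits follows for $d$.

It remains to treat the graph distance $d_{\rm gr}$. Given the map and the spins of its vertices, the edge lengths are independent, with densities $e^{-s}p_s(x,x')/C_{xx'}\lesssim e^{-s}$. There are $O(n2^k)$ simple paths with $k$ edges. A union bound gives a constant $K$ such that, with probability tending to $1$,
$$K^{-1}d_{\rm gr}-K\log n\le d\le Kd_{\rm gr}+K\log n.$$
Any limit for $d_{\rm gr}$ at scale $a_n$ is thus a geodesic space that is bi-Lipschitz equivalent to a real tree. It contains no simple closed curve, so it is itself a real tree. This completes the proof of (C).

## 6. Pure gravity, spin systems and lattice strings

### 6.1. Pure gravity

Take a single spin with $H=w=1$. Then $\mathcal H_y=\mathbb R$ and
$$\alpha_y^*\alpha_{y'}=e^{-(y+y')/2}\bigl(e^{\min(y,y')}-1\bigr).$$
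Formula (2.4) gives $Z_1=1$. It also gives $Z_2=7/3+5/3=4$, where the two terms come from the two non-crossing pairings. These are the numbers of maps of sizes $1$ and $2$.

Far from the root, $U_y$ becomes a constant $U$. Solving (1.3) by Fourier transform in the height gives $U^2(1-8tU)=1$. This equation has a square-root singularity at $t=1/(12\sqrt3)$, the known critical point of triangulations.

Here $Z_nt_c^n$ is of order $n^{-5/2}$, so (1.4) is sharp. Moreover, the maps rescaled by $n^{-1/4}$ converge to the Brownian sphere [19], which is not a tree. The exponent in (C) is therefore sharp too.

### 6.2. Spin systems and lattice strings

For $S=\{1,\dots,q\}$ and $H_{xx'}=(1+q\theta)\delta_{xx'}-\theta$, the matrix $C$ is proportional to $\delta_{xx'}+\theta$. As $\theta$ ranges over $(0,\infty)$, we obtain the ferromagnetic $q$-state Potts model at every temperature. The weights $w_x$ supply an arbitrary external field. Statements (A), (B) and (C) hold on the whole phase diagram, including its critical points.

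The same is true of $H=1-\theta\Delta$, where $\Delta$ is the Laplacian of any finite graph. Most of these models have no known solution.

Finally, $S=\mathbb Z^D$ with $H=1-\theta\Delta$ describes the planar $\mathrm{tr}\,\Phi^3$ lattice field theory, that is, random surfaces embedded in $D$ dimensions. Statements (A) and (B) hold for all $D$ and $\theta$, in particular beyond the barrier $D=1$ where the KPZ formula ceases to apply.

## 7. Conclusion and discussion

Both bounds come from operator positivity. The first rests on (3.1): a positive operator of trace one is at most the identity. The second rests on two successive square roots. The level is at most of order $n^{1/2}$, and the depth of a slice is at most of the order of the square root of the level, up to logarithms.

Maps weighted by spanning trees also have a contour coding [9], yet they violate (1.4). There, paired leaves lie at unrelated heights, so the argument of Sect. 3 has no counterpart. The use of geodesics is thus essential.

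Several questions are left open. We have not proved that the exponents $\gamma$ and $d$ exist. The sharp form of (B) is a summed statement, and it is natural to ask whether $Z_nt_c^n\gtrsim n^{-5/2}$ for every $n$.

For infinite $S$, our proof of (1.6) applies whenever $\zeta_1(t_c)<\infty$, because (3.6) then replaces Sect. 5.1. The remaining case is open. Finally, our construction uses cubic vertices and a propagator that is the Green function of a Markov chain. It does not cover every reflection positive interaction.

## Appendix A. Localization in height

We first prove (3.7). By (2.2), $\Sigma=\int\alpha_y\Sigma_y\alpha_y^*\,dy$ with $\|\Sigma_y\|\le2tu$. Its block between the heights $z$ and $z'$ therefore satisfies
$$\|\Sigma(z,z')\|\le2tu\,e^{-|z-z'|/2}. \tag{A.1}$$

Let $\psi\in\mathfrak H$ be supported in an interval of heights of length $2l$, with $l\ge1$. Then $\int\|\alpha_y^*\psi\|\,dy\le2\sqrt{2l}\,\|\psi\|$. Also $\|\alpha_y^*M\alpha_{y'}\|\le u$, by the Cauchy–Schwarz inequality. Using $M=1+\Sigma+\Sigma M\Sigma$ and $\Sigma\preceq1$, we get
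$$(\psi,M\psi)\lesssim(1+u)^3\,l\,\|\psi\|^2.$$
Hence
$$\bigl(\psi,(1-\Sigma)\psi\bigr)\ge\frac{\|\psi\|^4}{(\psi,M\psi)}\gtrsim\frac{\|\psi\|^2}{(1+u)^3\,l}. \tag{A.2}$$

For $j\geq 0$, let $\chi_j(z)=\cos\bigl(\pi(z-jl)/2l\bigr)$ if $|z-jl|\le l$, and $\chi_j(z)=0$ otherwise. Then $\sum_j\chi_j^2=1$. The operator $\Sigma-\sum_j\chi_j\Sigma\chi_j$ has blocks
$$\tfrac12\sum_j\bigl(\chi_j(z)-\chi_j(z')\bigr)^2\,\Sigma(z,z').$$
By (A.1), its norm is $\lesssim u/l^2$. Applying (A.2) to each $\chi_j\psi$, for arbitrary $\psi$, gives
$$1-\Sigma\succeq\frac{c_1}{(1+u)^3\,l}-\frac{c_2\,u}{l^2}$$
for some constants $c_1,c_2>0$. Taking for $l$ a large multiple of $(1+u)^4$ proves (3.7).

We now prove (5.1) by the Combes–Thomas argument [18], assuming that $u$ and $\|M\|$ are bounded. Let $g$ be a bounded function of the height with Lipschitz constant $\kappa_0\le1/4$. By (A.1),
$$\|e^g\Sigma e^{-g}-\Sigma\|\lesssim\kappa_0.$$
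For $\kappa_0$ small enough, it follows that $\|e^gMe^{-g}\|\le2\|M\|$.

Choose $g(z)=\kappa_0\min(|z-y'|,|y-y'|)$. Then $\|e^g\alpha_{y'}\|\lesssim1$ and $\|e^{-g}\alpha_y\|\lesssim e^{-\kappa_0|y-y'|}$, which gives the first bound in (5.1). The second follows in the same way with $y'=0$. One uses $M\Omega_x=\Omega_x+M\Sigma\Omega_x$ and the fact that the component of $\Sigma\Omega_x$ at height $z$ has norm $\lesssim e^{-z/2}$.
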